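\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathfrak B}
\newcommand{\M}{\mathcal M}
\newcommand{\Hm}{\mathcal H_m}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\phi}{\varphi}

\title{Bergman kernel expansion at singular and degenerate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Bergman kernel of the $m$-th power of a Hermitian line bundle has a complete asymptotic expansion at every point of a compact complex space, provided the line bundle is pulled back from a positive one by a holomorphic map. The singularities of the space and of the map are arbitrary. The expansion is in rational powers of $m$, with coefficients that are rational functions of $\log m$. On a projective variety it holds in $\mathcal C^\infty$ on each stratum of a finite stratification.
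\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact reduced complex space of pure dimension $n$, with a Hermitian metric $\omega_X$. Let $(L,h_L)$ be a Hermitian holomorphic line bundle and $(E,h_E)$ a Hermitian holomorphic vector bundle on $X$. All metrics are smooth, which at a singular point means that they are restrictions of smooth metrics under a local embedding. The Bergman kernel $\B_m(x)\in\operatorname{End}(E_x)$ is the restriction to the diagonal of the kernel of the orthogonal projection onto $H^0(X,L^m\otimes E)$. Its asymptotic theory began with Tian \cite{T} and Ruan \cite{R}, and its basic result is the following \cite{Ca,Ze}.

\begin{theorem}[Catlin, Zelditch]\label{CZ}
If $X$ is smooth and the curvature of $h_L$ is positive, then
\[
\B_m(x)\sim a_0(x)m^n+a_1(x)m^{n-1}+\cdots
\]
in the $\mathcal C^\infty$ topology.
\end{theorem}

Liu and Lu \cite{LL} derived this theorem from an abstract statement on Gram matrices of peak sections. For real analytic metrics the remainder is now known to be exponentially small after optimal truncation \cite{RSV}.

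Much less is known when $X$ is singular or the curvature degenerates. Orbifold metrics were treated by Dai, Liu and Ma \cite{DLM}. For semipositive metrics, Hsiao and Marinescu \cite{HM} obtained the expansion at points where the curvature is positive. Marinescu and Savale \cite{MS} obtained it at degenerate points of Riemann surfaces. In higher dimension, Cho, Kamimoto and Nose \cite{CKN} treated torus invariant quasihomogeneous models, following Kamimoto's work on domains \cite{K}. Recently Chiang \cite{Ch} proved the expansion for a larger class of quasihomogeneous models. For the pullback of a positive bundle, this covers finite ramification points of corank one. Chiang also found a leading term $m/\log m$ in a non-quasihomogeneous example, and asked about uniformity along a degenerate locus that may be singular.

In this paper we treat all pullbacks, on all spaces, at all points.

\begin{theorem}\label{main}
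Let $(A,h_A)$ be a positive line bundle on a compact complex manifold $Y$. Let $f\colon X\to Y$ be a holomorphic map that is not constant on any irreducible component of $X$, and let $(L,h_L)=f^*(A,h_A)$. Then for every $x\in X$ there are a positive integer $q$, a number $\alpha\in\frac1q\Z$, and rational functions $b_0,b_1,\dots$ with values in $\operatorname{End}(E_x)$, such that for every $N$
\begin{equation}\label{exp}
\B_m(x)=\sum_{j=0}^{N-1}b_j(\log m)\,m^{\alpha-j/q}+O\big(m^{\alpha-N/q}(\log m)^{C_N}\big).
\end{equation}
\end{theorem}

When $f$ is an embedding, this is the expansion at an arbitrary singular point of a projective variety. When $f$ is finite, it is the expansion at an arbitrary ramification point. The map may also contract subvarieties, or be a fibration with singular fibers. If only a power $L^l$ is a pullback, as happens for a semiample bundle, the theorem applies with $E\otimes L^r$ in place of $E$ and gives an expansion along each residue class modulo $l$.

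The next result answers the question of uniformity for pullbacks.

\begin{theorem}\label{strata}
In Theorem~\ref{main}, suppose that $X$ is projective. Then $X$ is a finite disjoint union of smooth locally closed algebraic subvarieties $S$ with the following property. On each $S$ the numbers $q$ and $\alpha$ can be taken constant, and the coefficients $b_j$ depend smoothly on $x$. Moreover \eqref{exp} holds in the $\mathcal C^\nu$ norm on compact subsets of $S$, for every $\nu$.
\end{theorem}

The leading term can be read off from a resolution. Let $K_x$ be the connected component of $f^{-1}(f(x))$ that contains $x$. Take a log resolution on which the ideal of the fiber and the Jacobian ideal are both invertible. Let $Z_j$ be the divisors over $K_x$, and let $\mu_j$ and $\kappa_j$ be the orders of these two ideals along $Z_j$.

\begin{theorem}\label{lead}
In Theorem~\ref{main}, let $E$ be the trivial Hermitian line bundle. Put $\alpha=\min_j(\kappa_j+1)/\mu_j$. Let $b+1$ be the largest number of divisors $Z_j$ that attain this minimum and have a common point. Then there are $\eps>0$ and a polynomial $P$ of degree $b$ such that
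\[
\B_m(x)=\frac{m^\alpha}{P(\log m)}\big(1+O(m^{-\eps})\big).
\]
\end{theorem}

For smooth $X$, the number $\alpha$ is the log canonical threshold of the fiber along $K_x$. This invariant already appears in the estimates of Chen and Lee \cite{CL} for the Bergman kernel of model domains. On an elliptic surface, for instance, $\B_m$ grows like $m$ on a smooth fiber, like $m/\log m$ on a nodal fiber, and like $m^{5/6}$ on a cuspidal fiber.

\begin{cor}\label{mult}
Let $X$ be a subvariety of $Y$, let $\omega_X$ be the restriction of the Chern form $c_1(A,h_A)$, and let $E$ be trivial. Then at every point $x$ the expansion \eqref{exp} holds and begins with
\[
\B_m(x)=\frac{m^n}{\operatorname{mult}_xX}+O(m^{n-\eps}).
\]
\end{cor}

\begin{rem}
Fractional powers occur already for curves. Let $X$ be the cubic $t\mapsto[1:t^2:t^3]$ with the Fubini--Study metric, and let $x$ be the cusp. The monomials in $t$ are orthogonal, so
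\[
\B_m(x)=\Big(\int_X(1+|t|^4+|t|^6)^{-m}\omega_X\Big)^{-1}=\frac m2-\frac{3\sqrt\pi}{16}\,m^{1/2}+O(1).
\]
\end{rem}

The method also applies to metrics that are not pullbacks. Suppose that $X$ is smooth and that the curvature form $\omega$ of $h_L$ is semipositive. We call $x$ a \emph{radial point of finite type} if there is a number $T$ with the following property. For every nonconstant holomorphic germ $\gamma\colon(\C,0)\to(X,x)$,
\begin{equation}\label{radial}
\gamma^*\omega=\big(a|\zeta|^{2l-2}+O(|\zeta|^{2l-1})\big)\sqrt{-1}\,d\zeta\wedge d\bar\zeta,\qquad a>0,\quad l\le T\ord\gamma .
\end{equation}
This holds, for example, if $h_L$ has a local weight $\sum|f_j|^2$, where the $f_j$ are holomorphic and $x$ is an isolated common zero. No homogeneity is required.

\begin{theorem}\label{rad}
Let $X$ be smooth, let $L$ be ample, and let $h_L$ be semipositive. Then \eqref{exp} holds at every radial point of finite type.
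\end{theorem}

\begin{rem}
Two cases are not treated here. One is that of finite type points at which the leading term in \eqref{radial} depends on $\arg\zeta$. The results of \cite{MS,Ch} include quasihomogeneous points of this kind. The other is the transition from one stratum to another in Theorem~\ref{strata}.
\end{rem}

Our proof follows the plan of \cite{LL}: we use Tian's peak sections, establish their almost orthogonality, and invert a Gram matrix. At a singular point there are no monomials and no scaling. We replace the degree of a monomial by the jumping number of a germ, in the sense of multiplier ideals. The main new step is a form of Ruan's almost orthogonality lemma for this filtration. It reduces the problem, to any prescribed order, to a finite matrix of Laplace integrals. The expansion of such integrals by resolution of singularities is classical \cite{AGV,Ba}.

The paper is organized as follows. In \S\ref{s2} we introduce the resolutions and the filtration. In \S\ref{s3} we prove an abstract expansion theorem under four assumptions. The first two are verified in \S\ref{s4}. The last two are verified in \S\ref{s5}, where Theorems~\ref{main}, \ref{lead} and \ref{rad} are proved. Appendix~\ref{appA} constructs the resolution at a radial point, and Appendix~\ref{appB} proves Theorem~\ref{strata}.

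\section{Preliminaries}\label{s2}

The letter $C$ denotes a constant independent of $m$. We write $u\asymp v$ if $C^{-1}v\le u\le Cv$. Sections of $L^m\otimes E$ carry the inner product
\[
(t,t')=\int_X\langle t,t'\rangle\,\omega_X^n/n!.
\]
Put $\Hm=H^0(X,L^m\otimes E)$. Fix a unit vector in $L_x$, and let $\xi\in E_x^*$. The squared norm of the functional $t\mapsto\xi(t(x))$ on $\Hm$ is the value at $\xi$ of the Hermitian form defined by $\B_m(x)$. By polarization, it is enough to expand these squared norms.

\begin{definition}
A function of $m$ has a \emph{$q$-expansion} if it satisfies \eqref{exp} for some $\alpha\in\frac1q\Z$ and some rational functions $b_j$.
\end{definition}

The coefficient of each power of $m$ in a $q$-expansion is unique. Functions with a $q$-expansion form a ring. If some coefficient is nonzero, the reciprocal also has a $q$-expansion, by the geometric series.

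\begin{definition}\label{model}
A \emph{model} at $x$ consists of the following data:
\begin{itemize}
\item a compact analytic set $K\ni x$ and a neighborhood $U$ of $K$;
\item a holomorphic frame $e$ of $L$ on $U$ with $|e|^2=e^{-\phi}$, where $\phi=0$ on $K$ and $\phi>0$ on $U\setminus K$;
\item a proper modification $\pi\colon W\to U$ with $W$ smooth, such that $Z=\pi^{-1}(K)$ is a simple normal crossing divisor.
\end{itemize}
We require each point of $Z$ to be the center of coordinates $y$ in which $Z=\{y_1\cdots y_r=0\}$ and the following hold.
\begin{enumerate}
\item[(a)] $\phi\circ\pi\asymp|y^\mu|^2$, where $\mu=(\mu_1,\dots,\mu_r,0,\dots,0)$ and the $\mu_j$ are positive integers.
\item[(b)] $\pi^*\omega_X^n$ is $|y^\kappa|^2$ times a smooth positive volume form, for some $\kappa\in\Z_{\ge0}^n$.
\item[(c)] For $j\le r$, the Taylor polynomial of $\phi\circ\pi$ of order $2\mu_j$ in $(y_j,\bar y_j)$ is $|y_j|^{2\mu_j}$ times a function of the other variables.
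\end{enumerate}
\end{definition}

\begin{lemma}\label{modelA}
In the situation of Theorem~\ref{main}, there is a model with $K=f^{-1}(f(x))$.
\end{lemma}

\begin{proof}
Choose coordinates $z$ centered at $f(x)$ and a frame of $A$ whose weight is $|z|^2+O(|z|^3)$. Let $e$ be the pullback of this frame. By Hironaka's theorem, there is a resolution $\pi$ on which the ideal generated by the components of $z\circ f$ and the Jacobian ideal of $\pi$ are invertible, and their divisors together have simple normal crossings. The Jacobian ideal is generated by the $n\times n$ minors of $d\pi$ in a local embedding of $X$.

The form $\pi^*\omega_X^n$ is a positive definite Hermitian form in these minors, which gives (b). Locally $z\circ f\circ\pi=y^\mu v$, with $v$ holomorphic and nowhere zero. Hence $\phi\circ\pi=|y^\mu|^2|v|^2+O(|y^\mu|^3)$, which gives (a) and (c).
\end{proof}

\begin{prop}\label{modelB}
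In the situation of Theorem~\ref{rad}, there is a model with $K=\{x\}$.
\end{prop}

This is proved in Appendix~\ref{appA}. From now on we fix a model and omit $\pi$ from the notation.

In the coordinates of Definition~\ref{model}, write $y_j=\rho_je^{\sqrt{-1}\theta_j}$ for $j\le r$ and $y''=(y_{r+1},\dots,y_n)$. By (a) and Taylor's formula,
\begin{equation}\label{Theta}
\phi=|y^\mu|^2\,\Theta,
\end{equation}
where $\Theta$ is a smooth positive function of $(\rho,\theta,y'')$, up to the faces $\rho_j=0$. It has the following properties.
\begin{enumerate}
\item[(i)] The restriction of $\Theta$ to $\rho_j=0$ does not depend on $\theta_j$. This is (c).
\item[(ii)] The coefficient of $\rho_j^l$ in the Taylor series of $\Theta$ in $\rho_j$ is a trigonometric polynomial in $\theta_j$ of degree at most $2\mu_j+l$. This holds because $\phi$ is smooth in $y_j$.
\end{enumerate}
By (i), $\Theta$ has a limit $\Theta_*>0$ at the center of the chart.

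Let $Z_j$ be the irreducible components of $Z$, with their multiplicities $\mu_j$ and $\kappa_j$. Let $q$ be the least common multiple of the $\mu_j$. Let $\M$ be the space of germs along $K$ of holomorphic sections of $E$ over $X$. For $s\in\M$ and $c\in\frac1q\Z_{>0}$ we define
\[
c(s)=\min_j\frac{\ord_{Z_j}s+\kappa_j+1}{\mu_j},\qquad F^c=\{s\in\M: c(s)\ge c\}.
\]
Then $F^{1/q}=\M$. The space $\M/F^c$ is finite dimensional, since it embeds in the space of sections of $E$ over a compact, possibly nonreduced, divisor. Put
\[
c_0=\max_j(\kappa_j+1)/\mu_j .
\]
For $c>c_0$, the elements of $F^c$ vanish on $K$, and in particular at $x$.

\section{An abstract version of the expansion}\label{s3}

In this section $\M$ is any vector space with a decreasing filtration by subspaces $F^c$ of finite codimension, where $c\in\frac1q\Z_{>0}$ and $F^{1/q}=\M$. Choose elements $s_i\in F^{c_i}$, with $c_1\le c_2\le\cdots$, so that those with $c_i=c$ form a basis of $F^c/F^{c+1/q}$. There are unique linear functionals $a_i$ on $\M$ such that
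\[
s-\sum_{c_i<c}a_i(s)s_i\in F^c\qquad\text{for all $s$ and $c$}.
\]
The functional $a_i$ vanishes on $F^{c_i+1/q}$. Let $\xi$ be a linear functional on $\M$ that vanishes on $F^c$ for $c>c_0$.

Let $\Hm$ be finite dimensional Hilbert spaces with linear maps $t\mapsto[t]\in\M$. We write $\xi(t)$ and $a_i(t)$ for $\xi([t])$ and $a_i([t])$. Let $B_m$ be the squared norm of $\xi$ on $\Hm$.

\begin{theorem}\label{abstract}
Suppose that there is $\gamma>0$ such that the following holds for every $\ell\in\frac1q\Z$ with $\ell>c_0$. Each $\Hm$ lies in a Hilbert space $\mathcal D_m$, which contains vectors $\sigma_i=\sigma_{i,m}$ for $c_i<\ell$. The map $[\,\cdot\,]$ extends linearly to $\mathcal D_m$, with $[\sigma_i]=s_i$. Finally, with constants that may depend on $\ell$:
\begin{enumerate}
\item $\operatorname{dist}(\sigma_i,\Hm)=O(m^{-\infty})$;
\item $|a_i(t)|\le Cm^{c_i/2}\|t\|$ for $t\in\mathcal D_m$;
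\item $|(\sigma_i,t)|\le Cm^{-c_i/2-\gamma(c-c_i)}\|t\|$ for $t\in\mathcal D_m$ with $[t]\in F^c$ and $c_i<c\le\ell$;
\item $(\sigma_i,\sigma_j)$ has a $q$-expansion with polynomial coefficients, and $\|\sigma_i\|^2\le Cm^{-c_i}(\log m)^n$.
\end{enumerate}
Let $B_m^\ell$ be the squared norm of $\xi$ on the span $V$ of the $\sigma_i$. Then
\begin{equation}\label{reduce}
|B_m-B_m^\ell|\le Cm^{c_0+1-2\gamma(\ell-c_0)},
\end{equation}
and $B_m$ has a $q$-expansion.
\end{theorem}

\begin{proof}
We have $\xi=\sum_{c_i\le c_0}\xi(s_i)a_i$, so (2) gives
\begin{equation}\label{xibound}
|\xi(t)|\le Cm^{c_0/2}\|t\|\qquad(t\in\mathcal D_m).
\end{equation}
Let $g\in\Hm$ represent $\xi$ on $\Hm$. Then $B_m=\|g\|^2\le Cm^{c_0}$.

Let $\Pi$ be the orthogonal projection onto $\Hm$. By (1) and \eqref{xibound},
\[
(\sigma_i,g)=\xi(\Pi\sigma_i)=\xi(\sigma_i)+O(m^{-\infty}).
\]
By (2), the coefficients of $v\in V$ with respect to the $\sigma_i$ are bounded by a power of $m$ times $\|v\|$. Therefore
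\begin{equation}\label{repro}
(v,g)=\xi(v)+O(m^{-\infty})\|v\|\qquad(v\in V).
\end{equation}

For $c\le\ell$ consider the tails
\[
\tau_c=g-\sum_{c_i<c}a_i(g)\sigma_i,\qquad [\tau_c]\in F^c.
\]
By (2) and (4),
\begin{equation}\label{crude}
\|\tau_c\|\le Cm^{(c_0+1)/2}.
\end{equation}
We have $a_i(g)=a_i(\tau_{c_i})$, so (2) also gives
\begin{equation}\label{coef}
|a_i(g)|\le Cm^{c_i/2}\|\tau_{c_i}\|.
\end{equation}

Let $c>c_0$. Then $\xi(\tau_c)=0$, so $(\tau_c,g)=O(m^{-\infty})$ by \eqref{repro}. Using (3) and \eqref{coef}, we obtain
\begin{align*}
\|\tau_c\|^2&=(\tau_c,g)-\sum_{c_i<c}\overline{a_i(g)}\,(\tau_c,\sigma_i)\\
&\le O(m^{-\infty})+C\|\tau_c\|\sum_{c'<c}m^{-\gamma(c-c')}\|\tau_{c'}\|.
\end{align*}
Hence
\[
\|\tau_c\|\le C\sum_{c'<c}m^{-\gamma(c-c')}\|\tau_{c'}\|+O(m^{-\infty}).
\]
It follows by induction on $c$ that
\[
\|\tau_c\|\le Cm^{(c_0+1)/2-\gamma(c-c_0)}\qquad(c\le\ell),
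\]
the cases $c\le c_0$ being contained in \eqref{crude}.

By \eqref{repro}, the orthogonal projection of $g$ onto $V$ differs by $O(m^{-\infty})$ from the vector that represents $\xi$ on $V$. Thus
\[
B_m=B_m^\ell+\operatorname{dist}(g,V)^2+O(m^{-\infty}).
\]
Since $\operatorname{dist}(g,V)\le\|\tau_\ell\|$, this proves \eqref{reduce}.

Let $G$ be the Gram matrix of the $\sigma_i$. Its size does not depend on $m$. By (2), $G\ge C^{-1}\operatorname{diag}(m^{-c_i})$. Together with (4) and Hadamard's inequality, this gives
\[
C^{-1}\le m^{\sum c_i}\det G\le C(\log m)^C.
\]
The determinant has a $q$-expansion with polynomial coefficients, so
\begin{equation}\label{det}
m^{\sum c_i}\det G=p(\log m)+O\big(m^{-1/q}(\log m)^C\big),
\end{equation}
where $p$ is a polynomial with $p(\log m)\ge C^{-1}$ for large $m$. By Cramer's rule, the entries of $G^{-1}$ have $q$-expansions whose denominators are powers of $p$.

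The number $B_m^\ell$ is the value of the Hermitian form $G^{-1}$ on the constant vector $(\xi(s_i))$, so it has a $q$-expansion. By \eqref{reduce} and uniqueness, each coefficient of this expansion is independent of $\ell$ once $\ell$ is large. These coefficients give the expansion of $B_m$.
\end{proof}

\section{Peak sections}\label{s4}

We return to the geometric situation. Fix $\ell$, and choose the germs $s_i$ with $c_i<\ell$ as in \S\ref{s3}. Let $\chi$ be a smooth cut-off function, supported where these germs are defined and equal to $1$ on a neighborhood $U_0$ of $K$. In the situation of Theorem~\ref{main}, we take $\chi=\chi_0\circ f$, where $\chi_0$ is supported in a small ball around $f(x)$. Put
\[
\sigma_i=\chi\,s_i\otimes e^m,\qquad \mathcal D_m=\Hm+\sum_i\C\sigma_i .
\]
Every $t\in\mathcal D_m$ is holomorphic on $U_0$. For any square integrable section $t$ that is holomorphic on $U_0$, let $[t]\in\M$ be the germ of $t/e^m$. Since $\phi(x)=0$, the vector $e(x)$ has unit length. So the quantity $B_m$ of \S\ref{s3}, for the functional $s\mapsto\xi(s(x))$, is the squared norm that we need to expand.

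We use H\"ormander's estimate in the following form \cite{De}. Let $M$ be a compact K\"ahler manifold and $F$ a Hermitian holomorphic vector bundle on $M$. Suppose that the curvature of $F\otimes K_M^{-1}$ dominates the K\"ahler form in the sense of Nakano. Then every $\bar\pa$-closed $F$-valued $(0,1)$-form $v$ equals $\bar\pa u$ for some $u$ with $\|u\|\le\|v\|$.

\begin{lemma}\label{peak}
In the situation of Theorem~\ref{main} or Theorem~\ref{rad}, there is $\eps>0$ such that $\operatorname{dist}(\sigma_i,\Hm)\le Ce^{-\eps m}$. Thus assumption (1) holds.
\end{lemma}

\begin{proof}
Consider first Theorem~\ref{rad}. The form $\bar\pa\sigma_i$ is supported where $\phi$ has a positive lower bound, so it is exponentially small. Let $h_+$ be a positive metric on $L$. For a fixed large $m_0$ and all $m\ge m_0$, the metric $h_L^{m-m_0}h_+^{m_0}h_E$ satisfies the curvature condition above. It is comparable to $h_L^mh_E$, uniformly in $m$. Hence $\bar\pa u=\bar\pa\sigma_i$ has a solution with $\|u\|\le Ce^{-\eps m}$, and $\sigma_i-u\in\Hm$.

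For Theorem~\ref{main} we solve the equation on $Y$. The sheaf $f_*E$ is coherent by Grauert's theorem, and its stalk at $f(x)$ is $\M$. By Serre's theorem, $A^{m_0}\otimes f_*E$ is generated by global sections for some $m_0$. These are sections $T_a\in H^0(X,L^{m_0}\otimes E)$. Hence, if the support of $\chi_0$ is small enough,
\[
\sigma_i=\sum_a f^*\big(\chi_0\,g_a\,e_A^{m-m_0}\big)\otimes T_a ,
\]
where the $g_a$ are holomorphic near $f(x)$ and $e_A$ is the frame of $A$ chosen in Lemma~\ref{modelA}.

Solve $\bar\pa u_a=\bar\pa(\chi_0g_ae_A^{m-m_0})$ on $Y$. The right side is exponentially small in the supremum norm, so $u_a$ is exponentially small in $L^2$. By the interior estimate for $\bar\pa$ on balls of radius $1/m$, it is also exponentially small in the supremum norm. The section $\sigma_i-\sum_af^*u_a\otimes T_a$ belongs to $\Hm$, and the lemma follows.
\end{proof}

We call the sections $\Pi\sigma_i$ the \emph{peak sections} at $x$.

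\begin{lemma}\label{coeff}
If $t$ is square integrable and holomorphic on $U_0$, then $|a_i([t])|\le Cm^{c_i/2}\|t\|$. Thus assumption (2) holds.
\end{lemma}

\begin{proof}
Let $w$ be a general point of some $Z_j$. Choose coordinates centered at $w$ in which $Z_j=\{y_1=0\}$, $\phi\asymp|y_1|^{2\mu_j}$, and the density of $\omega_X^n$ is comparable to $|y_1|^{2\kappa_j}$. Consider the functionals
\begin{equation}\label{fun}
s\longmapsto \pa_{y_1}^l s^a(w),\qquad \frac{l+\kappa_j+1}{\mu_j}\le c_i,
\end{equation}
where $s^a$ is a component of $s$ in a holomorphic frame of $E$.

As $j$, $w$, $l$ and $a$ vary, the common kernel of these functionals is $F^{c_i+1/q}$. This subspace has finite codimension and is annihilated by $a_i$. Hence $a_i$ is a finite linear combination of functionals of the form \eqref{fun}.

Take a polydisc centered at $w$, of radius $\delta\asymp m^{-1/(2\mu_j)}$ in $y_1$ and of fixed small radius in the other variables. The function $m\phi$ is bounded on it. By the orthogonality of monomials, $s=t/e^m$ satisfies
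\[
\delta^{2(l+\kappa_j+1)}\,|\pa^l_{y_1}s^a(w)|^2\le C\|t\|^2 .
\]
Since $\delta^{-2(l+\kappa_j+1)}\le Cm^{c_i}$, the lemma follows.
\end{proof}

\section{Ruan's lemma on a resolution}\label{s5}

At a smooth point with positive curvature, Ruan \cite[Lemma 3.2]{R} showed that a peak section is almost orthogonal to every section vanishing to higher order. The gain is a power of $m$ proportional to the difference of the orders. We prove the same statement for the filtration $F^c$.

In a chart of Definition~\ref{model}, let $d\Lambda$ be Lebesgue measure divided by $|y_1\cdots y_r|^2$. For $a>0$ and $\eps>0$ we have the elementary estimate
\begin{equation}\label{elem}
\int_{|y_j|<1}|y^\mu|^{2a}e^{-\eps m|y^\mu|^2}\,d\Lambda\le Cm^{-a}(\log m)^{r-1}.
\end{equation}
It follows by using the $\log|y_j|$, $j\le r$, as variables. Let $\bar\mu$ be the largest value of $\mu_1+\dots+\mu_r$ over all charts, and put $\gamma=1/(7\bar\mu)$.

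\begin{theorem}\label{ruan}
Let $s\in F^c$ be defined on the support of $\chi$, and let $c'>c$. Then there is a constant $C$ such that
\[
|(\chi s\otimes e^m,t)|\le Cm^{-c/2-\gamma(c'-c)}\|t\|
\]
for every square integrable section $t$ that is holomorphic on $U_0$ and has $[t]\in F^{c'}$. Thus assumption (3) holds.
\end{theorem}

\begin{proof}
Cover $Z$ by finitely many coordinate polydiscs $\Delta$ of radius less than $1$, lying over $U_0$. Take them so small that
\begin{equation}\label{pinch}
0.9\,\Theta_*\le\Theta\le1.1\,\Theta_*\quad\text{on }\Delta .
\end{equation}
The part of the inner product that comes from outside a neighborhood of $Z$ is exponentially small compared with $\|t\|$. By a partition of unity, it is enough to estimate integrals
\[
I=\int_\Delta T\,\overline S\,\eta\,e^{-m\phi}\,d\Lambda .
\]
Here $\eta$ is smooth with compact support, and $S$ and $T$ are components of $s$ and $t/e^m$, each multiplied by $y^\kappa y_1\cdots y_r$. In particular,
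\begin{equation}\label{Tnorm}
\int_\Delta|T|^2e^{-m\phi}\,d\Lambda\le C\|t\|^2 .
\end{equation}
Put $\nu_j=\lceil c\mu_j\rceil$ and $\nu'_j=\lceil c'\mu_j\rceil$. By the definition of the filtration, $S=y^\nu\widetilde S$ with $\widetilde S$ holomorphic, and $T$ is divisible by $y^{\nu'}$.

Split $\Delta$ into the sets
\[
\Delta_j=\{y\in\Delta:\ \rho_j=\min(\rho_1,\dots,\rho_r)\},\qquad j\le r,
\]
which overlap only in sets of measure zero. Each $\Delta_j$ is invariant under rotation of $y_j$, and
\begin{equation}\label{small}
\rho_j\le|y^\mu|^{1/\bar\mu}\quad\text{on }\Delta_j .
\end{equation}

Fix $j$ and put $\lambda=m|y^\mu|^2$, so that $e^{-m\phi}=e^{-\lambda\Theta}$. Let $N\ge0$ be the least integer with
\[
(2\mu_j+1)N\ge\nu_j'-\nu_j .
\]
Treating $\lambda$ as an independent parameter, we expand in $\rho_j$:
\[
\overline{\widetilde S}\,\eta\,e^{-\lambda\Theta}=\sum_{l<N}\rho_j^l\,Q_l+R .
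\]
By \eqref{pinch}, the remainder satisfies
\[
|R|\le C\rho_j^N(1+\lambda)^Ne^{-0.9\Theta_*\lambda}\le C\rho_j^Ne^{-0.8\Theta_*\lambda}.
\]

We claim that $Q_l$ is a trigonometric polynomial in $\theta_j$ of degree at most $(2\mu_j+1)l$. Indeed, the Taylor coefficients of order zero of $\overline{\widetilde S}\eta$ and of $\Theta$ do not depend on $\theta_j$, by (i). Their coefficients of order $i\ge1$ have degree at most $2\mu_j+i\le(2\mu_j+1)i$, by (ii). The coefficient $Q_l$ is a sum of products of such coefficients, of total order $l$, multiplied by functions independent of $\theta_j$. This proves the claim.

The function $T\bar y^\nu$ contains only Fourier modes of order at least $\nu_j'-\nu_j$ in $\theta_j$. For $l<N$ this number is greater than $(2\mu_j+1)l$. Since $\lambda$ does not depend on $\theta_j$, the terms $Q_l$ contribute nothing to the integral over $\Delta_j$.

It remains to estimate the contribution of $R$. Since $\nu_j\ge c\mu_j$, we have
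\[
\nu_j-c\mu_j+N\ge\frac{\nu_j'-c\mu_j}{2\mu_j+1}\ge\frac{c'-c}{3}.
\]
By \eqref{small}, it follows that on $\Delta_j$
\[
|\bar y^\nu R|\le C\,|y^\mu|^{a}e^{-0.8\Theta_*\lambda},\qquad a=c+\frac{c'-c}{3\bar\mu}.
\]
By \eqref{pinch}, $e^{m\phi}\le e^{1.1\Theta_*\lambda}$. The Cauchy--Schwarz inequality, \eqref{Tnorm} and \eqref{elem} now give
\[
|I|\le C\|t\|\Big(\int_\Delta|y^\mu|^{2a}e^{-0.5\Theta_*\lambda}\,d\Lambda\Big)^{1/2}\le Cm^{-a/2}(\log m)^{n}\|t\|.
\]
Since $a/2>c/2+\gamma(c'-c)$, the theorem follows.
\end{proof}

The last assumption is a standard property of Laplace integrals \cite{AGV,Ba}. We include the proof because $\Theta$ is smooth only in polar coordinates.

\begin{lemma}\label{laplace}
The inner products $(\sigma_i,\sigma_j)$ have $q$-expansions whose coefficients are polynomials of degree less than $n$. Moreover $\|\sigma_i\|^2\le Cm^{-c_i}(\log m)^{n-1}$. Thus assumption (4) holds.
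\end{lemma}

\begin{proof}
The bound follows from \eqref{elem}. Up to an exponentially small term, $(\sigma_i,\sigma_j)$ is a finite sum of integrals
\[
J(m)=\int e^{-m\phi}\,\eta\,|y^\kappa|^2\,dy,
\]
where $dy$ is Lebesgue measure and $\eta$ is smooth with compact support in a chart. For small $\operatorname{Re}w>0$, \eqref{Theta} gives
\[
\zeta(w):=\int\phi^{-w}\eta\,|y^\kappa|^2dy=\int_{(0,\infty)^r}\prod_{l\le r}\rho_l^{\,2\kappa_l+1-2\mu_lw}\,H(\rho,w)\,d\rho .
\]
Here $H$ is the integral of $\Theta^{-w}\eta\prod_{l>r}|y_l|^{2\kappa_l}$ over $\theta$ and $y''$.

The function $H$ is smooth with compact support in $\rho$, and entire in $w$. Its derivatives in $\rho$ grow at most polynomially in vertical strips. It is even in each $\rho_l$, because $\Theta$ and $\eta$ are invariant under $(\rho_l,\theta_l)\mapsto(-\rho_l,\theta_l+\pi)$.

Integrating by parts in the $\rho_l$, we see that $\zeta$ is meromorphic on $\C$, with polynomial growth in vertical strips. Its poles have order at most $r$ and lie among the numbers $(\kappa_l+1+k)/\mu_l$ with $k\in\Z_{\ge0}$. For small $\eps>0$,
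\[
J(m)=\frac1{2\pi\sqrt{-1}}\int_{\operatorname{Re}w=\eps}\Gamma(w)\zeta(w)m^{-w}\,dw .
\]
Moving the contour to the right gives the expansion.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{rad}]
A model exists by Lemma~\ref{modelA} or Proposition~\ref{modelB}. The assumptions of Theorem~\ref{abstract} are Lemma~\ref{peak}, Lemma~\ref{coeff}, Theorem~\ref{ruan} and Lemma~\ref{laplace}. So for every $\xi\in E_x^*$, the squared norm of $t\mapsto\xi(t(x))$ has a $q$-expansion. Polarization gives \eqref{exp}.
\end{proof}

\begin{rem}
If $Z$ is smooth, all poles in Lemma~\ref{laplace} are simple and no logarithm occurs. At a smooth point with positive curvature, a single blow-up gives a model with $q=1$. We then recover the pointwise form of Theorem~\ref{CZ}.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{lead}]
Choose a neighborhood $U_x$ of $K_x$ which, together with a disjoint neighborhood of $K\setminus K_x$, covers the support of $\chi$. Let $s\in\M$ be the germ equal to $1$ near $K_x$ and to $0$ near $K\setminus K_x$. Then $c(s)=\alpha$. Put $\sigma=\chi s\otimes e^m$.

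By (a) and (b), $\|\sigma\|^2\asymp m^{-\alpha}(\log m)^b$. Hence Lemma~\ref{laplace} gives
\[
\|\sigma\|^2=m^{-\alpha}P(\log m)\big(1+O(m^{-\eps})\big),\qquad\deg P=b .
\]
By Lemmas~\ref{peak} and~\ref{coeff}, the peak section $\Pi\sigma$ shows that $\B_m(x)\ge(1-O(m^{-\infty}))\|\sigma\|^{-2}$.

Conversely, let $T\in\Hm$ satisfy $T(x)=e(x)^m$. The function $T/e^m$ is constant on the compact connected set $K_x$. Therefore $t=\mathbf 1_{U_x}T-\sigma$ has its germ in $F^{\alpha+1/q}$. By Theorem~\ref{ruan},
\[
\|T\|^2\ge\|\sigma+t\|^2\ge\|\sigma\|^2+\|t\|^2-Cm^{-\alpha/2-\gamma/q}\|t\|\ge\|\sigma\|^2-Cm^{-\alpha-2\gamma/q}.
\]
Thus $\B_m(x)=(1+O(m^{-\eps}))\|\sigma\|^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mult}]
Here $K=\{x\}$, $\phi=|z|^2+O(|z|^3)$, and $\omega_X=\frac{\sqrt{-1}}{2\pi}\pa\bar\pa\phi$. The Lelong number of $X$ at $x$ equals its multiplicity \cite{Th}. So the volume of $X\cap\{\phi<u\}$ is asymptotic to $(\operatorname{mult}_xX)\,u^n/n!$ as $u\to0$. In the preceding proof we therefore have $\|\sigma\|^2\sim(\operatorname{mult}_xX)\,m^{-n}$. It follows that $\alpha=n$ and that $P$ is the constant $\operatorname{mult}_xX$.
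\end{proof}

\appendix

\section{Models at radial points}\label{appA}

We prove Proposition~\ref{modelB}, using a compactness argument that goes back to Zariski.

Fix coordinates $z$ centered at $x$ and an integer $d>2T$. Choose the frame $e$ so that $\phi=p+O(|z|^{d+1})$, where $p$ is a real polynomial of degree at most $d$ with no holomorphic or antiholomorphic monomials. For a nonconstant germ $\gamma$ through $0$, the Taylor series of $p\circ\gamma$ has no such monomials either. So \eqref{radial} gives
\begin{equation}\label{curve}
p\circ\gamma=a|\zeta|^{2l}+O(|\zeta|^{2l+1}),\qquad a>0,\quad l\le T\ord\gamma,
\end{equation}
and the same formula holds for $\phi\circ\gamma$.

Let $\mathfrak m$ be the ideal of $0$. Consider all compositions $\pi\colon W\to\C^n$ of blow-ups with smooth centers over $0$, such that $\mathfrak m\mathcal O_W$ is invertible and $Z=\pi^{-1}(0)$ has simple normal crossings. By Hironaka's theorem they form a directed system, and any $\mathfrak m$-primary ideal becomes invertible on one of them. Condition (b) of Definition~\ref{model} holds on every such $W$, since the Jacobian of $\pi$ vanishes only on $Z$.

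Call a point of $Z$ \emph{good} if condition (a) holds near it. Good points form an open set, and a point lying over a good point is good. If all points of $Z$ are good, then (c) follows by applying \eqref{curve} to the curves on which only $y_j$ varies. So it is enough to find a $W$ with no bad points.

Suppose that there is none. The sets of bad points form an inverse system of nonempty compact spaces. Hence there is a compatible family of bad points $y_W$. By Chevalley's extension theorem, the union of the algebraic local rings $\mathcal O_{W,y_W}$ is dominated by a valuation ring of $\C(z)$ with residue field $\C$. Let $v$ be its valuation.

Because the residue field is $\C$, the polynomials of degree at most $d$ that vanish at $0$ have a basis $(e_i)$ with pairwise distinct values $v(e_i)$. Write $p=\sum c_{ij}e_i\bar e_j$ and put
\[
I=\{i: v(e_i)<v(\mathfrak m^d)\},\qquad \Sigma=\{(i,j)\in I^2: c_{ij}\ne0\}.
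\]
Choose $W$ on which the ideals $(e_i)+\mathfrak m^d$ and $(e_ie_j:(i,j)\in\Sigma)+\mathfrak m^{2d}$ are invertible. Take coordinates $y$ centered at $y_W$ in which $Z$ is a union of coordinate hyperplanes, and write $\mathfrak m\mathcal O_W=(y^\nu)$.

An invertible ideal is generated at $y_W$ by any of its elements of least value. This has three consequences.
\begin{itemize}
\item For $i\notin I$, we have $e_i=O(|y^\nu|^d)$.
\item For $i\in I$, $e_i$ is a unit times a monomial $y^{\beta_i}$ that vanishes only on $Z$. The exponents satisfy $\beta_i\ge\nu$ and are pairwise distinct.
\item If $\Sigma\neq\emptyset$, one of the exponents $\beta_i+\beta_j$ with $(i,j)\in\Sigma$, say $\beta$, is componentwise smallest.
\end{itemize}
The terms of $p$ with $(i,j)\notin I^2$ are $O(|y^\nu|^{d+1})$.

Now apply \eqref{curve} to the curves $y_k=b_k\zeta^{w_k}$, where $b\in(\C^*)^n$ and $w\in\Z_{>0}^n$. Such a curve has order $w\cdot\nu$. Since $d>2T$, we conclude that $\Sigma\ne\emptyset$ and that $w\cdot\beta\le2T\,w\cdot\nu$ for all $w$. Hence $\beta\le2T\nu$, and
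\[
\phi\circ\pi=Q(y)+o(|y^\beta|),\qquad Q=\sum_{\substack{(i,j)\in\Sigma\\ \beta_i+\beta_j=\beta}}c'_{ij}\,y^{\beta_i}\bar y^{\beta_j},
\]
where all $c'_{ij}$ are nonzero.

Choose $w$ so that the numbers $w\cdot\beta_i$ are distinct. Then distinct monomials of $Q$ restrict to distinct monomials in $\zeta$ and $\bar\zeta$, all of degree $w\cdot\beta$. By \eqref{curve}, $Q=a|y^{\beta/2}|^2$ with $a>0$. Thus $y_W$ is good, which is a contradiction. \qed

\section{Families of models}\label{appB}

We prove Theorem~\ref{strata}. By Noetherian induction, it is enough to show that every irreducible subvariety of $X$ has a nonempty Zariski open subset $S$ with the stated property. We start with $S$ smooth and affine, with $f(S)$ contained in an affine open set $Y_0\subset Y$. We will shrink $S$ finitely many times.

\subsection*{Simultaneous resolution}
Let $u_1,\dots,u_k$ generate the ideal of the graph of $f|_S$ in $Y_0\times S$. Resolve $X$ so that the Jacobian ideal is invertible. Then resolve the product with $S$ further, so that the pullback of the ideal of the graph is invertible and all the divisors involved have simple normal crossings. Call the result $\mathbf W\to X\times S$, and let $D=\sum\mu_j\mathbf Z_j$ be the divisor of that ideal.

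By generic smoothness, we may assume that $\mathbf W$ and all intersections of these divisors are smooth over $S$, and that each fiber $\mathbf W_x\to X$ is birational. Locally on $S$, choose frames of $A$ that depend smoothly on $x$ and whose weights are positive Hermitian forms in $z-z(f(x))$, up to terms of third order. As in Lemma~\ref{modelA}, the fibers $\mathbf W_x$ are then models. Their charts depend holomorphically on $x$, and their multiplicities are constant. In particular $q$, $c_0$ and $\gamma$ are constant on $S$.

\subsection*{The filtrations}
For $c\in\frac1q\Z_{>0}$ define sheaves on $\mathbf W$ by
\[
\mathcal E^c=E\Big(-\sum_j(\lceil c\mu_j\rceil-\kappa_j-1)\mathbf Z_j\Big),\qquad \mathcal Q^c=\mathcal E^c/\mathcal E^{c+1/q}.
\]
Each $\mathcal Q^c$ is a vector bundle on a union of some of the $\mathbf Z_j$, so it is flat over $S$. Moreover $\mathcal Q^{c+1}=\mathcal Q^c(-D)$, and the $u_a$ generate $\mathcal O(-D)$ near $D$. By Serre's finiteness theorem, each
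\[
N^i=\bigoplus_cH^i(\mathbf W,\mathcal Q^c)
\]
is therefore a finitely generated graded module over the polynomial ring $\mathcal O(S)[u_1,\dots,u_k]$.

Let $\mathbf M$ be the module of algebraic sections of $E$ over $f^{-1}(Y_0)\times S$. It is filtered by the sheaves $\mathcal E^c$, and its associated graded module $\mathbf G$ is a submodule of $N^0$. By generic freeness, after shrinking $S$ once more, $\mathbf G$, $N^0/\mathbf G$ and all the $N^i$ are flat over $S$. Cohomology of the $\mathcal Q^c$ then commutes with base change. Consequently, for every $c$ and every $x\in S$, the fiber of $\mathbf G^c$ at $x$ injects into $H^0(\mathbf W_x,\mathcal Q^c)$.

Fix $\ell$. Locally on $S$, lift frames of the bundles $\mathbf G^c$ with $c<\ell$ to elements $s_i$ of $\mathbf M$. By the injectivity just proved, their restrictions $s_i(x)$ have linearly independent leading terms for every $x$.

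They also span $\M_x/F_x^\ell$. Indeed, they span $\mathbf M$ modulo its $\ell$-th filtration step. The restrictions of elements of $\mathbf M$ span $\M_x$ modulo any power of the maximal ideal of $f(x)$. Finally, multiplication by an element of that ideal raises $c(\cdot)$ by at least $1$.

So the $s_i(x)$ form a basis of the kind used in \S\ref{s3}, and they depend holomorphically on $x$.

\subsection*{Uniform estimates}
With these bases, the constants in Lemma~\ref{peak} and Theorem~\ref{ruan} are locally uniform in $x$. The same holds for Lemma~\ref{coeff}. Indeed, finitely many functionals \eqref{fun} that form a basis of the dual of $\M_x/F_x^{c_i+1/q}$ at one point still do so at nearby points. The expansions in Lemma~\ref{laplace} are locally uniform, and their coefficients are smooth in $x$.

It follows that \eqref{reduce} and \eqref{det} hold locally uniformly. The polynomial $p$ in \eqref{det} has smooth coefficients and satisfies $p(x,\log m)\ge C^{-1}$ for large $m$. Thus \eqref{exp} holds locally uniformly on $S$. Each $b_j$ is locally a polynomial in $\log m$ with smooth coefficients, divided by a power of such a $p$. In particular, all derivatives of $b_j$ in $x$ are bounded by powers of $\log m$.

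It remains to differentiate the remainder. In local frames, the Bergman kernel on $S\times S$ is holomorphic in the first variable and antiholomorphic in the second. The bound $\B_m\le Cm^{c_0}$, the Cauchy--Schwarz inequality, and Cauchy's estimates on balls of radius $1/m$ in $S$ give
\[
\|\B_m\|_{\mathcal C^{\nu+1}}\le Cm^{c_0+\nu+1}
\]
on compact subsets of $S$. So the remainder after $N'$ terms is $O(m^{c_0+\nu+2})$ in $\mathcal C^{\nu+1}$, with an exponent independent of $N'$. In $\mathcal C^0$ it is smaller than any given power of $m$ once $N'$ is large. By interpolation, the same is true in $\mathcal C^\nu$. The terms with $N\le j<N'$ are $O(m^{\alpha-N/q}(\log m)^C)$ in $\mathcal C^\nu$. This proves \eqref{exp} in the $\mathcal C^\nu$ norm. \qed

\end{document}
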